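\documentclass[12pt,reqno]{article}
\usepackage[a4paper,width=170mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,braket}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\eval}{\mathrm{eval}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Sewn Rows in High Dimensions:\\
Exponential Decay of Correlations without an Area Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
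\maketitle

\begin{abstract}
For every $D\geq 11$ we construct pure states of qubits on the $D$-dimensional torus whose correlations decay exponentially, uniformly over all pairs of regions, and whose entanglement entropy exceeds the area law by a power of the system size.
Hence the one-dimensional theorem of Brand\~ao and Horodecki does not extend to all dimensions.
The construction uses linear maps over a finite field and resembles the row sewing of Liu and Zhao \cite{LiuZhao}.
\end{abstract}

\tableofcontents

\section{Introduction}

The locality of a many-body state is usually measured in two ways.
One asks that correlations between distant regions decay exponentially, or that the entropy of a region be bounded by a multiple of its boundary area.
A unique gapped ground state has the first property in every dimension \cite{HastingsKoma,NachtergaeleSims}.
The area law for such states is due to Hastings on a chain \cite{HastingsArea}, and a proof for the square lattice appears in the recent preprint \cite{OpenAI}.

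Brand\~ao and Horodecki showed that in one dimension no Hamiltonian is needed: a pure state with exponential decay of correlations obeys an area law \cite{BH} (see also \cite{Cho}).
They asked whether the same is true in higher dimensions.
The difficulty is data hiding, by which two systems can be strongly entangled although all their correlation functions are small \cite{DLT,HLW}.
Hastings used quantum expanders to produce this effect in matrix product states \cite{HastingsExpander}, and random MERA states to test the sharpness of the one-dimensional bound \cite{HastingsMERA}.
Expanders also underlie the counterexample of \cite{AHLNSV} to an area law on general interaction graphs.
To our knowledge, no counterexample to the implication of \cite{BH} was known on a Euclidean lattice with fixed local dimension and fixed correlation length.

In this paper, we give one.
Our construction resembles one made for a different purpose.
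To realize fusion spin chains as boundary algebras, Liu and Zhao \cite{LiuZhao} couple two adjacent rows of a lattice by requiring that each local generator of a tower of algebras can be pulled through from one row to the other.
The relation then holds for the whole tower, and its solutions depend only on the composite of the two rows.
Our sewn rows satisfy a relation of the same form, if we take them to be linear maps over a finite field $\F$ and the tower to be $\mathrm{GL}_s(\F)$.
For this tower, sewing on one more site halves the Hilbert--Schmidt norm of every traceless observable, however large its support.

\begin{mainthm}[Theorem \ref{thm:main}]
Let $D\geq 11$ and $\delta=2-\frac{D-1}{D-5.35}$, so that $\delta>0.23$.
There are constants $c,\xi,l_0>0$ and, for infinitely many $L$, a pure state of qubits on $(\Z/L\Z)^D$ with the following properties.
Any operators $A,B$ whose supports are at distance $l\geq l_0$ satisfy
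\[
|\langle AB\rangle-\langle A\rangle\langle B\rangle|\leq 2^{-l/\xi}\|A\|\|B\|,
\]
and the entanglement entropy of one half of the torus is at least $cL^{D-1+\delta}$.
\end{mainthm}

This is the notion of decay used in \cite{BH}. The supports are arbitrary, and there is no prefactor depending on their size.
The exponent $\delta$ tends to $1$, the value for a volume law, as $D\to\infty$.

The sewn rows alone require large spins.
We obtain these from qubits by a recursion, in which each large spin is shared among a block of smaller ones by a code inside the sewn space.
The blocks overlap and move gradually, so that every thin cut of the lattice erases some large spins completely.
In high dimensions the spins grow at each step by enough to continue the recursion.

Several ingredients come from earlier work.
The code is a quantum version of the rank-metric codes of Delsarte and Gabidulin \cite{Delsarte,Gabidulin}; quantum Gabidulin codes appear in \cite{DelfosseZemor}.
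We use it as in secure network coding \cite{SilvaKschischang}, to obtain a ramp version of quantum secret sharing \cite{CGL}.
Expansion of the posets of subspaces and of low-rank matrices is familiar from the theory of high-dimensional expanders \cite{DDFH,Golowich}.
We prove all the statements about these objects that we need, except for the classical criterion for a Moore determinant to be nonzero.

Our result leaves the question open for $2\leq D\leq 10$.
The number $11$ comes from a count of qubits (Remark \ref{rem:eleven}), and we have no reason to believe it is optimal.
We also make no claim that our states are ground states of gapped local Hamiltonians.
They show that a proof of the area law for such ground states in all dimensions has to use more than the decay of correlations.

Section \ref{sec:trailer} describes the basic state on a ring.
Section \ref{sec:sewing} defines the sewn rows and proves the contraction estimate.
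Section \ref{sec:cor} compares the correlations of a state before and after encoding, and Section \ref{sec:blocks} constructs the blocks.
Section \ref{sec:examples} assembles the counterexamples.

\section{Trailer: A Ring of Large Spins}\label{sec:trailer}

Let $t$ be even, let $\F$ be the field with $16$ elements, and let $\K$ be its extension of degree $t$.
Consider a ring of $t$ sites.
A basis vector at a site is a pair $(e,w)$, where $e$ is a $t\times t$ idempotent of rank one over $\F$ and $w\in e\K^t$.
Such a site fits into $12t$ qubits.
For a suitable subspace $C\subset\K^t$ of dimension $t/2$, put
\begin{equation}\label{eqn:ring}
\ket{\psi}\propto\sum_{w\in C}\ \sum_{e_1+\dots+e_t=\one}\ket{e_1,e_1w}\otimes\dots\otimes\ket{e_t,e_tw},
\end{equation}
where the inner sum runs over the decompositions of the identity into mutually orthogonal idempotents of rank one.

We will see that any $s\leq t/2$ sites have entropy at least $4ts$, and that correlations at distance $l$ are at most $4\cdot2^{-\lfloor l/2\rfloor}$.
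Thus the correlation length does not depend on $t$, while half of the ring has entropy at least $2t^2$, far more than the number of qubits on its boundary sites.

This is not yet a counterexample, because the sites grow with $t$.
If we simply spread each site over many qubits, two regions separated by a thin cut could share every site between them, and the correlation bound would no longer apply.
Most of our work goes into spreading the sites in a way that prevents this.

\section{Sewn Rows over a Finite Field}\label{sec:sewing}

\subsection{Preliminaries}

Entropies are measured in bits.
For a pure state $\psi$ of a spin system and disjoint sets of sites $X,Y$, we write
\begin{equation}
\Cor_\psi(X:Y)=\sup|\langle AB\rangle_\psi-\langle A\rangle_\psi\langle B\rangle_\psi|,
\end{equation}
where $A,B$ have norm at most one and are supported on $X,Y$ respectively.
Embedding each site isometrically into a larger space changes neither correlations nor entropies.
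The distance on a graph is denoted by $d$.
On any matrix algebra, $\tau$ is the normalized trace and $\|A\|_2^2=\tau(A^*A)$.
Functions on a finite set are identified with diagonal matrices.

Throughout, $q=16$, $\F$ is the field with $q$ elements, and $[s]=(q^s-1)/(q-1)$.
In this section we fix integers $m\geq t\geq2$, and $\K$ is the extension of $\F$ of degree $m$.
Let $\Gr_s$ be the set of $s$-dimensional subspaces of $\F^t$.
The following estimate is standard.

\begin{lemma}\label{lem:grassmann}
Let $1\leq s<t$, and let $f$ be a function of mean zero on $\Gr_s$.
For $H\in\Gr_{s+1}$, let $g(H)$ be the average of $f$ over the $s$-dimensional subspaces of $H$.
Then $\|g\|_2\leq q^{-1/2}\|f\|_2$.
\end{lemma}
\begin{proof}
Let $T_s$ be the $0$--$1$ inclusion matrix from $\Gr_s$ to $\Gr_{s+1}$.
Two distinct elements of $\Gr_s$ span a space of dimension $s+1$ exactly when they meet in dimension $s-1$. Hence
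\[
T_s^*T_s=T_{s-1}T_{s-1}^*+([t-s]-[s])\one .
\]
Both $T_s$ and $T_s^*$ preserve constants and functions of mean zero.
Since
\[
q[s][t-s-1]-q[s-1][t-s]=[t-s]-[s],
\]
induction on $s$ shows that $T_s^*T_s\leq q[s][t-s-1]$ on functions of mean zero.
On constants its eigenvalue is $[s+1][t-s]$.
The ratio of these two numbers bounds $\|g\|_2^2/\|f\|_2^2$, and it is at most $1/q$.
\end{proof}

\subsection{Sewing two rows}

For $0\leq s\leq t$, define
\begin{equation}
P_s=\{(E,w): E\in M_t(\F),\ E^2=E,\ \operatorname{rank}E=s,\ w\in E\K^t\}.
\end{equation}
We call $(E,w)\in P_s$ and $(E',w')\in P_{s'}$ \emph{orthogonal} if $EE'=E'E=0$. Their sum then lies in $P_{s+s'}$.
We write $E'\leq E$ if $EE'=E'E=E'$, and $(E',w')\leq(E,w)$ if in addition $w'=E'w$.
The Hilbert space of one site is $\cH=\ell^2(P_1)$. It satisfies
\begin{equation}\label{eqn:dimension}
\dim\cH\leq q^{2t+m}\leq 2^{12m}.
\end{equation}

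A configuration $(p_1,\dots,p_s)\in P_1^s$ is \emph{admissible} if its entries are mutually orthogonal.
It can be read as two rows.
Write $p_i=(u_iv_i,u_ic_i)$, where $u_i$ is a column and $v_i$ a row over $\F$, and $c_i\in\K$.
The upper row is the matrix $U$ with columns $u_i$, and the lower row is the matrix $W$ with rows $(v_i,c_i)$.
Admissibility means that $v_iu_j=\delta_{ij}$.
This condition is preserved by $(U,W)\mapsto(Ug,g^{-1}W)$ for $g\in \mathrm{GL}_s(\F)$, and a configuration determines $(U,W)$ up to a diagonal $g$.

\begin{definition}[cf. \cite{LiuZhao}]
A vector $\psi\in\cH^{\otimes s}$ is \emph{sewn} if it is supported on admissible configurations and satisfies
\begin{equation}\label{eqn:pull}
\psi(Ug,g^{-1}W)=\psi(U,W)
\end{equation}
for every $g\in\mathrm{GL}_s(\F)$ that acts only on two consecutive coordinates.
The \emph{evaluation} of an admissible configuration is the composite of its rows,
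\[
\eval(p_1,\dots,p_s)=UW=p_1+\dots+p_s\in P_s .
\]
\end{definition}

The fiber of $\eval$ over $(E,w)$ is in bijection with the ordered decompositions of $E\F^t$ into $s$ lines, so all fibers have the same size.
Define isometries
\[
J_s:\ell^2(P_s)\to\cH^{\otimes s},\qquad J_{s,s'}:\ell^2(P_{s+s'})\to\ell^2(P_s)\otimes\ell^2(P_{s'}),
\]
with positive normalizing constants, by
\begin{equation}
J_s\ket p\propto\sum_{\eval(p_1,\dots,p_s)=p}\ket{p_1,\dots,p_s},\qquad
J_{s,s'}\ket p\propto\sum_{p'\in P_s,\ p'\leq p}\ket{p'}\otimes\ket{p-p'}.
\end{equation}

\begin{lemma}\label{lem:eval}
The range of $J_s$ is the space of sewn vectors.
These vectors are invariant under permutations of the sites, and
\begin{equation}\label{eqn:factor}
J_{s+s'}=(J_s\otimes J_{s'})J_{s,s'} .
\end{equation}
\end{lemma}
\begin{proof}
The diagonal matrices and the matrices acting on two consecutive coordinates generate $\mathrm{GL}_s(\F)$, so a sewn vector satisfies \eqref{eqn:pull} for all $g$.
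If $UW=(E,w)$, then the columns of $U$ form a basis of $E\F^t$, and they determine $W$.
Thus the orbits of $\mathrm{GL}_s(\F)$ are the fibers of $\eval$, which proves the first claim.
The fibers are invariant under permutations.
Finally, the fiber over $p\in P_{s+s'}$ is the disjoint union, over $p'\leq p$ in $P_s$, of the products of the fibers over $p'$ and $p-p'$.
This gives \eqref{eqn:factor}.
\end{proof}

\subsection{Adding one site}

An observable on $s$ sewn sites acts on $s+1$ sewn sites through the map
\[
\Phi_s:\mathcal B(\ell^2(P_s))\to\mathcal B(\ell^2(P_{s+1})),\qquad \Phi_s(A)=J_{s,1}^*(A\otimes\one)J_{s,1}.
\]
By \eqref{eqn:factor}, every operator $A$ on $\cH^{\otimes s}$ satisfies
\begin{equation}\label{eqn:iterate}
J_{s+j}^*(A\otimes\one)J_{s+j}=\Phi_{s+j-1}\circ\dots\circ\Phi_s(J_s^*AJ_s).
\end{equation}

\begin{proposition}\label{prop:contraction}
For $1\leq s<t$, the map $\Phi_s$ is unital and preserves $\tau$.
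If $\tau(A)=0$, then $\|\Phi_s(A)\|_2\leq\frac12\|A\|_2$.
\end{proposition}
\begin{proof}
Let $\alpha$ be the number of elements of $P_1$ below a given element of $P_{s+1}$, and $\alpha'$ the number orthogonal to a given element of $P_s$.
Counting orthogonal pairs gives $\alpha'|P_s|=\alpha|P_{s+1}|$.
We have
\begin{equation}\label{eqn:entries}
\Phi_s(A)_{pp'}=\frac1\alpha\sum_{a\in P_1,\ a\leq p,\ a\leq p'}A_{p-a,\,p'-a},
\end{equation}
from which the first assertion follows.
We split the traceless operators into three orthogonal subspaces.
The computations below show that $\Phi_s$ respects this splitting, so it suffices to treat each subspace separately.

We will use the following observation twice.
Let $E$ have rank $s+1$, and let $e=uv\leq E$ be a uniformly random idempotent of rank one.
Then the line $\F u$ is uniform in the column space of $E$, and $\F v$ is uniform in its row space.
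Therefore a nontrivial $\F$-linear condition on $u$, or on $v$, holds with probability at most $[s]/[s+1]\leq1/q$.

\smallskip
\emph{Operators with zero diagonal.}
By \eqref{eqn:entries}, their images also have zero diagonal.
Let $p=(E,w)$ and $p'=(E',w')$ be distinct elements of $P_{s+1}$.
If $a=(uv,uvw)\leq p$ also lies below $p'$, then
\[
(E-E')u=0,\qquad v(E-E')=0,\qquad v(w-w')=0 .
\]
Suppose these conditions held for all $u$ in the column space and all $v$ in the row space of $E$.
Then $E\leq E'$, hence $E=E'$, and $w-w'=E(w-w')=0$, a contradiction.
So the sum in \eqref{eqn:entries} has at most $\alpha/q$ terms.
Each entry of $A$ occurs in at most $\alpha'$ of these sums.
By the Cauchy--Schwarz inequality,
\[
\|\Phi_s(A)\|_2^2\leq\frac{\alpha'}{q\alpha|P_{s+1}|}\sum_{x,x'\in P_s}|A_{xx'}|^2=\frac1q\|A\|_2^2 .
\]

\smallskip
\emph{Functions of $(E',w')$ with mean zero in $w'$ for every $E'$.}
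Fix a nontrivial additive character $\chi$ of $\K$.
The characters of $E'\K^t$ are the maps $w'\mapsto\chi(yw')$, where $y$ is a row over $\K$ with $yE'=y$.
Expand
\[
f(E',w')=\sum_{y\neq0}\hat f(E',y)\chi(yw'),
\]
with $\hat f(E',y)=0$ unless $yE'=y$. Then
\[
\Phi_s(f)(E,w)=\sum_{y\neq 0,\ yE=y}\chi(yw)\,\frac1\alpha\sum_{e\leq E}\hat f(E-e,y),
\]
where $e=uv$ has rank one.
A term of the inner sum vanishes unless $yu=0$, and this condition is nontrivial because $yE\neq0$.
So at most $\alpha/q$ terms are nonzero.
If $E$ and $e\leq E$ are uniformly random, then so is $E-e$.
Parseval's identity and the Cauchy--Schwarz inequality therefore give $\|\Phi_s(f)\|_2^2\leq\|f\|_2^2/q$.

\smallskip
\emph{Functions of $E'$ alone, with mean zero.}
Taking the column space and the row space identifies idempotents with pairs $(H,R)$ of subspaces of equal dimension on which the pairing of rows with columns is nondegenerate.
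The relation $E'\leq E$ becomes $H'\subset H$, $R'\subset R$.
Choose flags $H'\subset H$ and $R'\subset R$ of dimensions $(s,s+1)$ independently and uniformly.
Each of the pairs $(H',R')$ and $(H,R)$ is nondegenerate with probability at least
\[
\prod_{j\geq1}(1-q^{-j})\geq 1-\frac1{q-1}.
\]
So both are nondegenerate with some probability $\pi\geq1/2$. Conditioned on this event, they form a uniformly random pair $E'\leq E$.

Let $f$ be a function of $E'$ with mean zero, and $g$ any function of $E$.
Extend them by zero to functions $\tilde f,\tilde g$ on all pairs of subspaces.
This does not increase their norms, and $\tilde f$ has mean zero.
Applying Lemma \ref{lem:grassmann} to both tensor factors, we obtain
\[
|\tau(\bar g\,\Phi_s(f))|=\frac1\pi\Big|\mathbb E\big[\overline{\tilde g(H,R)}\,\tilde f(H',R')\big]\Big|\leq 2q^{-1/2}\|g\|_2\|f\|_2 .
\]
Since $q=16$, the result follows.
\end{proof}

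\subsection{A code of sewn vectors}

Choose $\gamma_1,\dots,\gamma_t\in\K$ linearly independent over $\F$, which is possible because $m\geq t$.
For $j\leq t$, let $C_j\subset\K^t$ be the $\K$-span of the columns
\[
(\gamma_1^{q^i},\dots,\gamma_t^{q^i})^{\mathsf T},\qquad 0\leq i<j .
\]
The Moore matrix $(\eta_k^{q^i})_{1\leq k\leq j,\,0\leq i<j}$ is invertible whenever $\eta_1,\dots,\eta_j\in\K$ are linearly independent over $\F$ \cite[Lemma 3.51]{LN}.
Since $x\mapsto x^q$ is $\F$-linear, it follows that
\begin{equation}\label{eqn:moore}
\text{every $j\times t$ matrix of rank $j$ over $\F$ maps $C_j$ bijectively onto $\K^j$.}
\end{equation}

Let $1\leq r\leq t/2$.
We define an isometry $V:\ell^2(C_{t-r}/C_r)\to\cH^{\otimes t}$ by
\begin{equation}\label{eqn:code}
V\ket c=|C_r|^{-1/2}\sum_{w\in c}J_t\ket{\one,w}.
\end{equation}
It encodes $4m(t-2r)$ qubits.
For $m=t$ and $r=t/2$, its range is spanned by the state \eqref{eqn:ring}.
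For a set $S$ of $s$ sites and an operator $A$ on these sites, put
\[
\Pi_S=J_sJ_s^*,\qquad \omega_S(A)=\tau(J_s^*AJ_s).
\]
Thus $\omega_S$ is the maximally mixed sewn state on $S$.

\begin{lemma}\label{lem:code}
For every $S$ we have $\Pi_SV=V$.
If $|S|\leq r$, then $V^*AV=\omega_S(A)\one$ for every operator $A$ supported on $S$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:eval} we may take $S=\{1,\dots,s\}$, and the first claim follows from \eqref{eqn:factor}.
For the second, put $A_0=J_s^*AJ_s$. We have
\[
J_{s,t-s}\ket{\one,w}\propto\sum_{E}\ket{E,Ew}\otimes\ket{\one-E,(\one-E)w},
\]
where $E$ runs over the idempotents of rank $s$.
The matrix $\one-E$ has rank at least $t-r$, so it is injective on $C_{t-r}$ by \eqref{eqn:moore}.
Hence the second tensor factor determines both $E$ and $w\in C_{t-r}$.
It follows that $\bra{c'}V^*AV\ket c$ vanishes for $c'\neq c$, and that for $c'=c$ it is the average of $\bra{E,Ew}A_0\ket{E,Ew}$ over $E$ and $w\in c$.
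Since $s\leq r$, \eqref{eqn:moore} also shows that $E$ maps $C_r$ onto $E\K^t$.
So $(E,Ew)$ is uniform in $P_s$, and the average is $\tau(A_0)$.
\end{proof}

\section{Correlations of Encoded States}\label{sec:cor}

We now apply many copies of the code at once.
Because Lemma \ref{lem:code} is exact and Proposition \ref{prop:contraction} is a Hilbert space estimate, the error will not depend on the number of copies.

\begin{definition}\label{def:blocks}
Let $G$ be a finite connected graph and $1\leq r\leq t/2$.
A \emph{$(t,r)$-system of blocks} in $G$ is a finite family $(Q_z)_{z\in Z}$ of connected sets of $t$ vertices such that, with the notation
\[
X'=\{z\in Z:|X\cap Q_z|>r\},
\]
we have $X'\cap Y'=\emptyset$ whenever $d(X,Y)\geq2$.
\end{definition}

Given such a system and $m\geq t$, we place at each vertex one register $\cH$ for every block that contains it.
Applying \eqref{eqn:code} to each block gives an isometry $\cV=\bigotimes_{z\in Z}V_z$ from a spin system on $Z$ to a spin system on $G$.
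If $A$ is supported on $X$, then $\cV^*A\cV$ is supported on $X'$ by Lemma \ref{lem:code}.
In this section $\psi$ is any pure state on $Z$, and $\Psi=\cV\psi$.

\begin{lemma}\label{lem:replace}
Let $Y\subset\widetilde Y$ be sets of vertices, and let $Z_0\subset Z$.
Suppose that for each $z\in Z_0$,
\[
Y\cap Q_z\neq\emptyset,\qquad |\widetilde Y\cap Q_z|\leq r,\qquad |(\widetilde Y\setminus Y)\cap Q_z|\geq j .
\]
For $B$ supported on $Y$, let $B_0$ be obtained from $B$ by applying the state $\omega_{Y\cap Q_z}$ to the registers of the block $z$, for every $z\in Z_0$.
Then $\|B_0\|\leq\|B\|$ and $\cV^*B_0\cV=\cV^*B\cV$. Moreover,
\[
|\langle AB\rangle_\Psi-\langle AB_0\rangle_\Psi|\leq2^{-j}\|A\|\|B\|
\]
for every $A$ supported outside $\widetilde Y$.
\end{lemma}
\begin{proof}
The map $B\mapsto B_0$ is unital and completely positive, hence contractive, and $\cV^*B_0\cV=\cV^*B\cV$ by Lemma \ref{lem:code}.

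Let $J$ be the tensor product, over $z\in Z_0$, of the isometries $J_s$ for the registers of the block $z$ on $Y$.
Define $\widetilde J$ in the same way for $\widetilde Y$.
Let $\mathcal R$ be the space of the remaining registers on $Y$, and let $\rho$ be the restriction of $\Psi$ to $\mathcal B(\mathcal R)$.
Put $T=J^*BJ$, so that $B_0=(\tau\otimes\mathrm{id})(T)$.
By \eqref{eqn:iterate},
\[
\widetilde T:=\widetilde J^*(B-B_0)\widetilde J=(\Phi\otimes\mathrm{id})(T-\one\otimes B_0),
\]
where $\Phi=\bigotimes_{z\in Z_0}\Phi^{(z)}$ and each $\Phi^{(z)}$ is a composite of at least $j$ maps $\Phi_s$.

The projection $\widetilde J\widetilde J^*$ fixes $\Psi$ and commutes with $A$. Therefore
\[
\langle A(B-B_0)\rangle_\Psi=\bra\Psi A\,\widetilde J\,\widetilde T\widetilde J^*\ket\Psi .
\]
By Lemma \ref{lem:code}, the restriction of $\Psi$ to $\mathcal R$ and the registers on $\widetilde Y$ of the blocks in $Z_0$ is the product state $\big(\bigotimes_{z\in Z_0}\omega_{\widetilde Y\cap Q_z}\big)\otimes\rho$. Hence
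\[
\|\widetilde J\,\widetilde T\widetilde J^*\Psi\|^2=(\tau\otimes\rho)(\widetilde T^*\widetilde T).
\]
The right side is the squared norm of $\widetilde T$ in the tensor product of the GNS spaces of $\tau$ and $\rho$.

By Proposition \ref{prop:contraction}, each $\Phi^{(z)}$ sends $\one$ to $\one$ and maps $\one^\perp$ to $\one^\perp$ with norm at most $2^{-j}$.
The same is then true of the tensor product $\Phi$.
The vector $T-\one\otimes B_0$ is the orthogonal projection of $T$ onto the tensors whose first factor lies in $\one^\perp$, so its norm is at most $\|T\|\leq\|B\|$.
Thus $\widetilde T$ has GNS norm at most $2^{-j}\|B\|$, which proves the estimate.
\end{proof}

For nonempty sets $X,Y$ at distance $l\geq2$ and $1\leq j\leq l-1$, put
\begin{equation}\label{eqn:levels}
X_j=\{v:d(v,X)<j\},\qquad Y_j=\{v:d(v,X)>j\}.
\end{equation}
Then $X\subset X_j$, $Y\subset Y_j$ and $d(X_j,Y_j)\geq2$.

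\begin{proposition}\label{prop:cor}
If $d(X,Y)=l\geq2$, then
\[
\Cor_\Psi(X:Y)\leq\Cor_\psi(X':Y')+4\cdot2^{-\lfloor l/2\rfloor}.
\]
\end{proposition}
\begin{proof}
Let $j=\lfloor l/2\rfloor$, and let $A,B$ be supported on $X,Y$, with norms at most one.
Consider the blocks that meet both $X$ and $Y$.
Such a block is connected, so $d(\cdot,X)$ takes all the values $0,\dots,l$ on it.
It therefore contains at least $j-1$ vertices of $X_j\setminus X$ and at least $j-1$ vertices of $Y_j\setminus Y$.
Let $Z_1$ index those of these blocks with $|Y_j\cap Q_z|\leq r$, and let $Z_2$ index the others.
By Definition \ref{def:blocks}, $|X_j\cap Q_z|\leq r$ for $z\in Z_2$.

Apply Lemma \ref{lem:replace} to $Y\subset Y_j$ and $Z_1$, replacing $B$ by $B_0$.
Then apply it to $X\subset X_j$ and $Z_2$, replacing $A$ by $A_0$. This gives
\[
|\langle AB\rangle_\Psi-\langle A_0B_0\rangle_\Psi|\leq2\cdot2^{-(j-1)} .
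\]
No block has registers in the supports of both $A_0$ and $B_0$. Since $\cV$ is a tensor product over blocks,
\[
\cV^*A_0B_0\cV=(\cV^*A_0\cV)(\cV^*B_0\cV)=(\cV^*A\cV)(\cV^*B\cV).
\]
The last two factors have norm at most one and are supported on $X'$ and $Y'$.
Their expectations in $\psi$ are $\langle A\rangle_\Psi$ and $\langle B\rangle_\Psi$, and the claim follows.
\end{proof}

\section{Large Spins from Moving Blocks}\label{sec:blocks}

To iterate Proposition \ref{prop:cor}, we need the index set $Z$ to be a graph in which $X'$ and $Y'$ are again far apart.
From now on $D\geq11$ is fixed.

\subsection{Subdivided tori}

For $N\geq3$ and $\ell\geq1$, let $G(N,\ell)$ be the graph obtained from the torus $(\Z/N\Z)^D$ by replacing each edge with a path of $\ell$ edges.
We call the vertices of the original torus \emph{nodes}.
The \emph{cell} of a node $v$ consists of $v$ and the interior vertices of the paths from $v$ to $v+\mathbf e_1,\dots,v+\mathbf e_D$.
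The cells are connected, they partition the graph, and each has $D(\ell-1)+1$ vertices.
A \emph{cube of side $k$} is the union of the cells of the nodes in a set $v+\{0,\dots,k-1\}^D$.

\begin{lemma}\label{lem:iso}
Let $d(X,Y)\geq2$, and suppose that each of $X,Y$ contains at least one third of the vertices of a cube of side $k<N$.
Then the cube has at least $k^{D-1}/(16D)$ vertices outside $X\cup Y$.
\end{lemma}
\begin{proof}
Call a cell \emph{mixed} if it is contained in neither $X$ nor $Y$.
A mixed cell contains a vertex outside $X\cup Y$, because it is connected.
If the cube has at least $k^D/12$ mixed cells, we are done.
Otherwise at least $k^D/4$ of its cells lie in $X$, and at least $k^D/4$ lie in $Y$.
Join each cell of the first kind to each cell of the second by the lattice path that changes the coordinates one after another, in their natural order.
The cells of neighboring nodes are adjacent, so each of these paths passes through a mixed cell.
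A given cell lies on at most $Dk^{D+1}$ of the paths.
Hence there are at least $k^{2D}/(16Dk^{D+1})$ mixed cells.
\end{proof}

Let $b\geq15D$ be an integer, and put
\begin{equation}\label{eqn:parameters}
\begin{gathered}
K=512D^2,\qquad \ell'=Kb\ell,\qquad \mu=2^DD\ell',\\
t=b^D(D(\ell-1)+1),\qquad \beta=\frac{b^{D-1}}{32D},\qquad r=\Big\lfloor\frac t2-\frac\beta8\Big\rfloor .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:blocks}
For $N\geq 3$, there is a $(t,r)$-system of blocks in $G(bN,\ell)$, indexed by the vertices of $G(N,\ell')$, with the following properties.
\begin{enumerate}
\item If $z$ lies in the cell of $v$, then $Q_z$ is contained in the cells of $bv+\{0,\dots,2b-1\}^D$. In particular, each vertex lies in at most $\mu$ blocks.
\item If $d(X,Y)=l\geq2$ and $X',Y'$ are nonempty, then $d(X',Y')\geq2l-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $Q(u)$ for the cube of side $b$ based at the node $u$ of $G(bN,\ell)$.
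Consider the path from $v$ to $v+\mathbf e_i$ in $G(N,\ell')$.
For $0\leq j\leq b$, assign the cube $Q(bv+j\mathbf e_i)$ to its vertex number $jK\ell$.

It remains to interpolate between two consecutive cubes $Q,\widetilde Q$ in $K\ell$ steps.
Their intersection $Q_0$ is connected and contains a cube of side $b-1$.
Each of $Q\setminus Q_0$ and $\widetilde Q\setminus Q_0$ has $t/b$ vertices.
Since $Q$ and $\widetilde Q$ are connected, we can order each of these two sets so that the union of $Q_0$ with any initial segment is connected.
For $0\leq k\leq t/b$, take the union of $Q_0$, the first $t/b-k$ vertices of $Q\setminus Q_0$, and the first $k$ vertices of $\widetilde Q\setminus Q_0$.
This is a connected set of $t$ vertices.
We let $k$ increase from $0$ to $t/b$ in $K\ell$ steps, each of size at most
\[
\Big\lceil\frac{t}{bK\ell}\Big\rceil\leq\Big\lceil\frac\beta{16}\Big\rceil\leq\frac\beta8 .
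\]
This defines all the blocks, and $|Q_z\setminus Q_{z'}|\leq\beta/8$ for adjacent $z,z'$.
Property (1) holds by construction, since a cell of $G(N,\ell')$ has at most $D\ell'$ vertices.

We claim that
\begin{equation}\label{eqn:three}
d(X,Y)\geq2,\quad z\in X',\quad z'\in Y'\quad\Longrightarrow\quad d(z,z')\geq3 .
\end{equation}
Suppose instead that $d(z,z')\leq2$. Then
\[
|X\cap Q_z|>\frac t2-\frac\beta8,\qquad |Y\cap Q_z|>\frac t2-\frac{3\beta}8 .
\]
So fewer than $\beta/2$ vertices of $Q_z$ lie outside $X\cup Y$.
On the other hand, both of these numbers exceed $2t/5$.
The block $Q_z$ contains a cube of side $b-1$, which misses at most $Dt/b\leq t/15$ of its vertices.
Hence each of $X,Y$ has at least $t/3$ vertices in this cube.
By Lemma \ref{lem:iso}, the cube has at least $(b-1)^{D-1}/(16D)\geq\beta$ vertices outside $X\cup Y$.
This contradiction proves \eqref{eqn:three}. In particular, the blocks form a $(t,r)$-system.

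For (2), take a path from $X'$ to $Y'$, and use the sets \eqref{eqn:levels}.
By \eqref{eqn:three}, for each $1\leq j\leq l-1$ the path has at least two interior vertices outside $(X_j)'\cup(Y_j)'$.
If $z\notin(Y_j)'$, then at least $t-r>r$ vertices of $Q_z$ are within distance $j$ of $X$, so $z\in(X_k)'$ for all $k>j$.
Thus the vertices found for different $j$ are distinct.
The path has at least $2(l-1)$ interior vertices, which proves (2).
\end{proof}

\subsection{One step of the recursion}

Put $a=D-5.35$ and $n(\ell)=\lfloor\ell^a\rfloor$.
From now on, every vertex of $G(N,\ell)$ carries $n(\ell)$ qubits.
The notation $\asymp$ means equality up to positive factors depending only on $D$.

\begin{lemma}\label{lem:count}
There is $\ell_0$, depending only on $D$, such that the following holds for $\ell\geq\ell_0$ and $b=\lceil\ell^{0.3}\rceil$.
For a suitable $m\geq t$, the isometry $\cV$ of the system in Proposition \ref{prop:blocks} encodes the spin system on $G(N,\ell')$ into the spin system on $G(bN,\ell)$, up to on-site embeddings.
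\end{lemma}
\begin{proof}
Take $m=\lfloor n(\ell)/(12\mu)\rfloor$.
By \eqref{eqn:dimension} and Proposition \ref{prop:blocks}(1), the registers at a vertex fit into $n(\ell)$ qubits.
Each block encodes $4m(t-2r)\geq m\beta$ qubits.
So we need $b\geq15D$, $m\geq t$ and $m\beta\geq n(\ell')$.
By \eqref{eqn:parameters}, for large $\ell$,
\[
m\asymp\ell^{a-1.3},\qquad t\asymp\ell^{1+0.3D},\qquad \beta\asymp\ell^{0.3(D-1)},\qquad n(\ell')\asymp\ell^{1.3a}.
\]
Consequently
\[
\frac mt\asymp\ell^{\,0.7D-7.65},\qquad \frac{m\beta}{n(\ell')}\asymp\ell^{\,0.3(D-1-a)-1.3}=\ell^{\,0.005}.
\]
Both exponents are positive for $D\geq11$, so all three conditions hold when $\ell$ is large.
\end{proof}

\begin{remark}\label{rem:eleven}
With $b\asymp\ell^x$ and a general exponent $a$, the two exponents above are positive exactly when $2+(D+1)x<a<D-2-1/x$.
Such $x>0$ and $a$ exist if and only if $D-4>2\sqrt{D+1}$, that is, $D\geq11$.
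\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Parallel rings}

Let $\ell$ be large, let $m=\lfloor n(\ell)/12\rfloor$, and let $N$ be the largest even integer with $N\ell\leq m$.
Since $a>1$, we may assume that $N\geq64$.
The paths in the direction $\mathbf e_1$ form $N^{D-1}$ disjoint rings in $G(N,\ell)$, each with $t=N\ell$ vertices.
These rings are a $(t,t/2)$-system of blocks.
The code \eqref{eqn:code} is one-dimensional for $r=t/2$, so it defines a pure state $\varphi_\ell$ on $G(N,\ell)$. Vertices outside the rings are in a fixed pure state.

Let $\Lambda_1$ be the union of the cells of the nodes with $0\leq v_1<N/2-4$.
Let $\Lambda_2$ be the union of those with $N/2\leq v_1<N-4$.

\begin{lemma}\label{lem:rings}
If $d(X,Y)=l\geq2$, then $\Cor_{\varphi_\ell}(X:Y)\leq4\cdot2^{-\lfloor l/2\rfloor}$.
The mutual information of $\Lambda_1$ and $\Lambda_2$ in $\varphi_\ell$ is at least $2mtN^{D-1}$.
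\end{lemma}
\begin{proof}
The first claim is Proposition \ref{prop:cor} with a trivial input state.
By Lemma \ref{lem:code}, any $s\leq t/2$ sites of one ring have entropy $\log_2|P_s|$, which lies between $4ms$ and $12ms$.
Each ring is in a pure state. It has $t/2-4\ell$ sites in each of $\Lambda_1,\Lambda_2$, and $8\ell$ other sites.
Its contribution to the mutual information is therefore at least
\[
8m\Big(\frac t2-4\ell\Big)-96m\ell=4mt-128m\ell\geq2mt .
\]
Summing over the rings proves the second claim.
\end{proof}

The same argument, for a single ring with $m=t$, gives the statements in Section \ref{sec:trailer}.

\subsection{Qubits on the torus}

\begin{theorem}\label{thm:main}
Let $D\geq11$ and $\delta=2-(D-1)/(D-5.35)$.
There are $c,\xi,l_0>0$, depending only on $D$, and for infinitely many even $L$ a pure state $\Psi$ with one qubit at each site of $(\Z/L\Z)^D$, such that:
\begin{enumerate}
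\item $\Cor_\Psi(X:Y)\leq2^{-d(X,Y)/\xi}$ for all sets $X,Y$ with $d(X,Y)\geq l_0$;
\item the entropy of $\Lambda=\{x:0\leq x_1<L/2\}$ is at least $cL^{D-1+\delta}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Start from the constant $\ell_0$ of Lemma \ref{lem:count}, and define
\[
b_k=\lceil\ell_k^{0.3}\rceil,\qquad \ell_{k+1}=Kb_k\ell_k .
\]
Fix a large integer $h$. Let $\psi_h=\varphi_{\ell_h}$, with the parameters $m,N,t$ of the previous subsection.
Put $N_h=N$ and $N_k=b_kN_{k+1}$.
For $k=h-1,\dots,0$, let $\psi_k$ be the state on $G(N_k,\ell_k)$ obtained by encoding $\psi_{k+1}$ as in Lemma \ref{lem:count}.

A cell of $G(N_0,\ell_0)$ carries at most $D\ell_0n(\ell_0)$ qubits.
Fix an integer $\lambda$, depending only on $D$, with $\lambda^D\geq D\ell_0n(\ell_0)$, and put $L=\lambda N_0$.
Place the qubits of the cell of $v$ in the box $\lambda v+\{0,\dots,\lambda-1\}^D$, and fill the unused sites with $\ket0$.
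This turns $\psi_0$ into a pure state $\Psi$ on $(\Z/L\Z)^D$. The number $L$ is even and tends to infinity with $h$.

\smallskip
\emph{Correlations.}
Let $X^{(0)},Y^{(0)}$ be sets at distance at least $l\geq2$ in $G(N_0,\ell_0)$.
Put $X^{(k+1)}=(X^{(k)})'$ and $Y^{(k+1)}=(Y^{(k)})'$.
If one of these sets is empty, the correlation at that level vanishes.
As long as both are nonempty, Proposition \ref{prop:blocks}(2) gives $d(X^{(k)},Y^{(k)})\geq l+k$.
By Proposition \ref{prop:cor} at the levels $k<h$ and Lemma \ref{lem:rings} at the level $h$,
\begin{equation}\label{eqn:total}
\Cor_{\psi_0}(X^{(0)}:Y^{(0)})\leq\sum_{k\geq0}4\cdot2^{-\lfloor(l+k)/2\rfloor}\leq20\cdot2^{-l/2}.
\end{equation}
Now let $X,Y\subset(\Z/L\Z)^D$, and let $X^{(0)},Y^{(0)}$ be the unions of the cells whose boxes meet them.
The corresponding sets of nodes are at distance at least $d(X,Y)/\lambda-D$ in $(\Z/N_0\Z)^D$.
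Collapsing each cell to its node does not increase distances, so the same lower bound holds for $d(X^{(0)},Y^{(0)})$.
Then \eqref{eqn:total} gives (1), with $\xi=4\lambda$ and $l_0$ large enough.

\smallskip
\emph{Entropy.}
Give every vertex in the cell of a node $v$ of $G(N_k,\ell_k)$ the position $v_1/N_k\in\mathbb R/\Z$.
By Proposition \ref{prop:blocks}(1), a vertex of level $k+1$ at position $x$ is encoded into vertices at positions in $[x,x+2/N_{k+1})$.
Since $\sum_{k=1}^h2/N_k\leq4/N$, all the vertices into which $\Lambda_1$ is successively encoded have positions in $[0,1/2)$.
Those for $\Lambda_2$ have positions in $[1/2,1)$.
Each isometry $V_z$ can be undone by a channel acting on its own block.
Hence the state of $\Lambda_1\cup\Lambda_2$ in $\psi_h$ is obtained from $\Psi$ by applying one channel to $\Lambda$ and another to its complement.
Since $\Psi$ is pure, monotonicity of the mutual information and Lemma \ref{lem:rings} give
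\[
S_\Psi(\Lambda)=\tfrac12I_\Psi(\Lambda:\Lambda^c)\geq mtN^{D-1}.
\]

Write $\ell=\ell_h$. We have $mt\asymp\ell^{2a}$.
Moreover $b_0\cdots b_{h-1}\leq\ell$, so that
\[
L\leq\lambda N\ell\leq\lambda\ell^a .
\]
The first of these inequalities gives $N\geq L/(\lambda\ell)$, and the second gives $\ell^a\geq L/\lambda$.
As $2a-(D-1)=a\delta>0$, we conclude that
\[
S_\Psi(\Lambda)\geq c'L^{D-1}\ell^{\,2a-(D-1)}\geq cL^{D-1+\delta},
\]
with $c',c>0$ depending only on $D$. This proves (2).
\end{proof}

\begin{remark}
The boundary of $\Lambda$ is crossed by $2L^{D-1}$ edges.
So a projected entangled pair state on the torus that equals $\Psi$ must have bond dimension at least $2^{cL^\delta/2}$, although $\Psi$ has a fixed correlation length.
\end{remark}

\begin{thebibliography}{DDFH18}

\bibitem[AHL+14]{AHLNSV}
D.~Aharonov, A.~W. Harrow, Z.~Landau, D.~Nagaj, M.~Szegedy, and U.~Vazirani.
Local tests of global entanglement and a counterexample to the generalized area law.
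In \emph{Proc. 55th IEEE Symposium on Foundations of Computer Science}, 2014.

\bibitem[BH15]{BH}
F.~G. S.~L. Brand\~ao and M.~Horodecki.
Exponential decay of correlations implies area law.
\emph{Comm. Math. Phys.}, 333:761--798, 2015.

\bibitem[CGL99]{CGL}
R.~Cleve, D.~Gottesman, and H.-K. Lo.
How to share a quantum secret.
\emph{Phys. Rev. Lett.}, 83:648--651, 1999.

\bibitem[Cho18]{Cho}
J.~Cho.
Realistic area-law bound on entanglement from exponentially decaying correlations.
\emph{Phys. Rev. X}, 8:031009, 2018.

\bibitem[DDFH18]{DDFH}
Y.~Dikstein, I.~Dinur, Y.~Filmus, and P.~Harsha.
Boolean function analysis on high-dimensional expanders.
In \emph{Proc. APPROX/RANDOM}, 2018.

\bibitem[Del78]{Delsarte}
P.~Delsarte.
Bilinear forms over a finite field, with applications to coding theory.
\emph{J. Combin. Theory Ser. A}, 25:226--241, 1978.

\bibitem[DLT02]{DLT}
D.~P. DiVincenzo, D.~W. Leung, and B.~M. Terhal.
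Quantum data hiding.
\emph{IEEE Trans. Inform. Theory}, 48:580--598, 2002.

\bibitem[DZ24]{DelfosseZemor}
N.~Delfosse and G.~Z\'emor.
Correction of circuit faults in a stacked quantum memory using rank-metric codes.
arXiv preprint, 2024.

\bibitem[Gab85]{Gabidulin}
E.~M. Gabidulin.
Theory of codes with maximum rank distance.
\emph{Problems Inform. Transmission}, 21:1--12, 1985.

\bibitem[Gol23]{Golowich}
L.~Golowich.
From Grassmannian to simplicial high-dimensional expanders.
In \emph{Proc. 64th IEEE Symposium on Foundations of Computer Science}, 2023.

\bibitem[Has07a]{HastingsArea}
M.~B. Hastings.
An area law for one-dimensional quantum systems.
\emph{J. Stat. Mech.}, P08024, 2007.

\bibitem[Has07b]{HastingsExpander}
M.~B. Hastings.
Entropy and entanglement in quantum ground states.
\emph{Phys. Rev. B}, 76:035114, 2007.

\bibitem[Has15]{HastingsMERA}
M.~B. Hastings.
Random MERA states and the tightness of the Brand\~ao--Horodecki entropy bound.
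arXiv preprint, 2015.

\bibitem[HK06]{HastingsKoma}
M.~B. Hastings and T.~Koma.
Spectral gap and exponential decay of correlations.
\emph{Comm. Math. Phys.}, 265:781--804, 2006.

\bibitem[HLW06]{HLW}
P.~Hayden, D.~W. Leung, and A.~Winter.
Aspects of generic entanglement.
\emph{Comm. Math. Phys.}, 265:95--117, 2006.

\bibitem[LN97]{LN}
R.~Lidl and H.~Niederreiter.
\emph{Finite Fields}.
Cambridge University Press, second edition, 1997.

\bibitem[LZ26]{LiuZhao}
Z.~Liu and Z.~Zhao.
Frustration-free models for topological holography: fusion spin chains as boundary algebras.
arXiv preprint, September 2026.

\bibitem[NS06]{NachtergaeleSims}
B.~Nachtergaele and R.~Sims.
Lieb--Robinson bounds and the exponential clustering theorem.
\emph{Comm. Math. Phys.}, 265:119--130, 2006.

\bibitem[Ope26]{OpenAI}
OpenAI.
A two-dimensional area law from a global spectral gap.
Preprint, \url{github.com/openai/math}, September 2026.

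\end{thebibliography}
\end{document}
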